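\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Uin}{U^{\rm in}}
\newcommand{\Ufin}{U^{\rm fin}}

\begin{document}

\title[Controllability of ideal MHD by an electromotive force]{Global exact controllability of ideal incompressible magnetohydrodynamic flows by a localized electromotive force alone}
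\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ideal incompressible magnetohydrodynamics in an arbitrary smoothly bounded three-dimensional vessel with impermeable, perfectly conducting walls. The only control is an electromotive force in the induction equation, supported in an arbitrarily small open set that touches each component of the wall. We prove that two smooth states can be joined exactly, in any prescribed time, if and only if they have the same magnetic fluxes and the same angular momenta about the symmetry axes of the vessel. First, the system linearized near a return method trajectory is controlled by impulses in both equations. The mechanical impulses are then replaced by the Maxwell stress of short magnetic pulses. A Nash--Moser iteration, which uses one new generation of pulses at each step, removes the resulting errors.
\end{abstract}

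\maketitle

\section*{Introduction}

A perfect fluid can be steered exactly between any two states by pumping fluid through a small part of the boundary. This was shown by Coron \cite{Coron96} in two dimensions and by Glass \cite{Glass} in three. For ideal magnetohydrodynamics (MHD), the corresponding study was started by Rissel and Wang \cite{RW} and continued in \cite{KNV,Rissel,KO}. In these works the fluid is moved mechanically, by inflow and outflow or by a body force, and the magnetic field is controlled as well. A conducting fluid in a closed vessel is, however, more naturally actuated electromagnetically. Whether this alone suffices is a question taken up recently by De Nitti, Rissel and Xu \cite{DRX}. We answer it for exact controllability with localized controls.

Let $\Omega\subseteq\mathbb{R}^3$ be a bounded connected open set with smooth boundary $\Gamma$ and outward unit normal $\n$. Denote the components of $\Gamma$ by $\Gamma_1,\dots,\Gamma_I$. The control region $\omega\subseteq\overline\Omega$ is any relatively open set with
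\begin{equation}\label{eq:omega}
\omega\cap\Gamma_i\neq\emptyset\quad\text{for all } i\in\{1,\dots,I\}.
\end{equation}
The velocity $u$, the magnetic field $B$ and the total pressure $p$ obey
\begin{equation}\label{eq:MHD}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-(B\cdot\nabla)B+\nabla p=0, & \text{in }\Omega\times(0,T),\\
\partial_t B+(u\cdot\nabla)B-(B\cdot\nabla)u=\curl E, & \text{in }\Omega\times(0,T),\\
\dv u=\dv B=0, & \text{in }\Omega\times(0,T),\\
u\cdot\n=B\cdot\n=0, & \text{on }\Gamma\times(0,T),\\
u(\cdot,0)=u_0,\ B(\cdot,0)=B_0, & \text{in }\Omega.
\end{cases}
\end{equation}
The control $E$ is an electromotive force. It is supported in $\omega$ and satisfies $E\times\n=0$ on $\Gamma$, as required at a perfectly conducting wall. No force acts in the momentum equation, and no fluid crosses the wall. The aim is to achieve
\begin{equation}\label{eq:end}
u(\cdot,T)=u_T,\quad B(\cdot,T)=B_T\quad\text{in }\Omega.
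\end{equation}

Two finite-dimensional obstructions are visible at once. Let
\begin{gather*}
\cH:=\{h\in C^\infty(\overline\Omega;\mathbb{R}^3)\mid \curl h=0,\ \dv h=0,\ h\cdot\n=0\text{ on }\Gamma\},\\
\cK:=\{R\text{ rigid}\mid R\cdot\n=0\text{ on }\Gamma\},
\end{gather*}
where a field is called rigid if $R(x)=c_1+c_2\times x$. The dimension of $\cH$ is the first Betti number of $\Omega$, and $\cK$ consists of the infinitesimal rotations that preserve $\Omega$. No control changes the magnetic fluxes $\int_\Omega B\cdot h$, $h\in\cH$, or the angular momenta $\int_\Omega u\cdot R$, $R\in\cK$. We shall prove that there is no other obstruction.

\section{Main results and outline of the work}

Smooth functions are smooth up to the boundary, and supports are taken in $\overline\Omega$. For $s\in\mathbb{N}_0$, the norm of $H^s(\Omega)$ is $\|\cdot\|_s$. For time-dependent functions we put $|U|_s:=\int\|U(t)\|_s\,dt$, the integral being taken over the time interval under consideration. Orthogonality refers to $L^2(\Omega)$. The Leray projection $P$ onto divergence-free fields tangent to $\Gamma$ is bounded on each $H^s(\Omega)$. The state spaces are
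\begin{align*}
X^s&:=\{(u,B)\in H^s(\Omega;\mathbb{R}^3)^2\mid Pu=u,\ PB=B\},\\
X_0^s&:=\{(u,B)\in X^s\mid u\perp\cK,\ B\perp\cH\},
\end{align*}
and $X^\infty$, $X^\infty_0$ are their intersections over all $s$. A \emph{control of class $C^\ell$} on $[0,T]$ is a field $E\in C^\ell([0,T];C^\infty(\overline\Omega;\mathbb{R}^3))$ with compact support in $\omega\times(0,T)$ and with $E\times\n=0$ on $\Gamma$.

\begin{thrm}\label{thm:main}
Assume \eqref{eq:omega}, and let $T>0$ and $\ell\in\mathbb{N}_0$. For all $(u_0,B_0)$ and $(u_T,B_T)$ in $X^\infty$, the following are equivalent.
\begin{enumerate}
\item There is a control $E$ of class $C^\ell$ such that \eqref{eq:MHD} has a solution $(u,B)\in C^{\ell+1}([0,T];X^\infty)$ satisfying \eqref{eq:end}.
\item One has $\int_\Omega(B_T-B_0)\cdot h\,dx=0$ for all $h\in\cH$, and $\int_\Omega(u_T-u_0)\cdot R\,dx=0$ for all $R\in\cK$.
\end{enumerate}
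\end{thrm}

The solution is unique once $E$ is given. The data may be arbitrarily large, and the fluxes and angular momenta need not vanish.

\begin{crllr}\label{cor:main}
If $\Omega$ is simply connected and has no axis of rotational symmetry, then any two states in $X^\infty$ can be joined as in Theorem~\ref{thm:main}. In any $\Omega$, two unmagnetized states $(u_0,0),(u_T,0)\in X^\infty$ can be joined if and only if $u_T-u_0\perp\cK$.
\end{crllr}

\begin{rmrk}
Assumption \eqref{eq:omega} cannot be weakened. If $\omega\cap\Gamma_i=\emptyset$, then $B$ is frozen into the fluid near $\Gamma_i$, and the flow preserves $\Gamma_i$. Hence $B_0=0$ forces $B_T=0$ on $\Gamma_i$, which is not implied by condition (2).
\end{rmrk}

\begin{rmrk}
Boundary controls are obtained by restriction. Let $\Omega'\subseteq\Omega$ be open and such that $\omega:=\overline\Omega\setminus\overline{\Omega'}$ satisfies \eqref{eq:omega}. Then the solutions of Theorem~\ref{thm:main} satisfy the unforced MHD equations in $\Omega'$, without the corrector $\nabla q$ of \cite{RW}. For this purpose only the flux condition is needed, because the angular momenta can be matched by changing $u_T$ in a ball contained in $\omega$.
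\end{rmrk}

\begin{rmrk}
We treat only smooth data and dimension three. In the plane the statement would have to be changed, since there the Lorentz force also preserves the circulation of $u$ along each boundary component.
\end{rmrk}

\subsection{Related literature and outline of the proofs}
Rissel and Wang \cite{RW} proved global exact controllability in a planar duct with an additional gradient term in the induction equation. Kukavica, Novack and Vicol \cite{KNV} removed this term in rectangles and identified the flux condition. Rissel \cite{Rissel} treated simply connected planar domains by boundary controls, and doubly connected ones by interior controls in both equations. There the flux is zero and the control region contains a cut; nonzero fluxes and optimal control regions are posed as open problems. Kukavica and O\.za\'nski \cite{KO} studied boundary controllability in three dimensions. They remove the magnetic field piece by piece and then apply the theorem of Glass.

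The closest work on magnetic actuation is \cite{DRX}. It proves approximate controllability on the three-dimensional torus, for ideal as well as diffusive MHD, with a very degenerate magnetic forcing that depends on two functions of time. This forcing is either not localized, or it is localized in a sheet and accompanied by a velocity control. Exact controllability fails for that class in the ideal case. Our controls are not finite-dimensional, but they are localized and purely electromagnetic, and they reach the target exactly in a domain with walls. For Boussinesq flows, approximate controllability through the temperature alone was shown by Nersesyan and Rissel \cite{NR}.

We use the return method of Coron \cite{Coron92}, with flushing flows in the spirit of \cite{Coron96,Glass}. Cutting off the magnetic field in the control region goes back to \cite{Rissel,KO}. That a field of size $\tau^{-1/2}$, held for a time $\tau$, changes the velocity through a quadratic term is the mechanism of Agrachev and Sarychev \cite{AS}; it is applied to the Lorentz force in \cite{DRX}. The idea of first admitting fictitious controls and then eliminating them is taken from Coron and Lissy \cite{CL} and from Alabau-Boussouira, Coron and Olive \cite{ACO}. Our iteration is a variant of H\"ormander's scheme \cite{Hormander}. The following difficulties are particular to \eqref{eq:MHD}.
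\begin{itemize}
\item Vorticity on the wall stays on the wall. It has to be changed there by magnetic fields that are tangent to the wall. This is done by the exact identity in Lemma~\ref{lem:stress}.
\item A localized Maxwell stress exerts no net force or torque on the region that contains it, except through the wall. The missing directions are recovered from the interaction of vortices with the whole boundary (Lemma~\ref{lem:moments}).
\item If the fluxes are nonzero, then $B$ cannot be driven to zero, and tracking supports does not yield exact controllability. We construct instead a right inverse of the linearized problem that persists under perturbation of the trajectory (Proposition~\ref{prop:linear}).
\item Near $B=0$, the control does not act on the velocity to first order, and a pulse imitates a mechanical impulse only approximately. We therefore insert an infinite train of ever shorter pulses into the trajectory.
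\end{itemize}

Section~\ref{sec:prep} contains the basic estimates and the geometric constructions. In Section~\ref{sec:main}, the main results are deduced from a local statement, which is proved in Section~\ref{sec:local}.

\section{Preparations and notations}\label{sec:prep}

For $U=(u,B)$, we write \eqref{eq:MHD} as
\begin{equation}\label{eq:abstract}
\partial_tU+\cN(U,U)=(0,\curl E).
\end{equation}
Here $\cN$ is the symmetric bilinear map determined by
\[
\cN(U,U):=\big(Q(u)-Q(B),\,-\curl(u\times B)\big),\qquad Q(v):=P\big((v\cdot\nabla)v\big).
\]
Local existence and uniqueness in $X^s$, $s\geq3$, for \eqref{eq:abstract} and its linearization are classical; see Schmidt \cite{Schmidt} and Secchi \cite{Secchi}. In Els\"asser variables both are transport equations along tangent fields, perturbed by operators bounded on $H^s$. We need the following quantitative form.

\begin{lmm}\label{lem:basic}
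Let $s\geq3$, and consider a time interval of length at most one.
\begin{enumerate}
\item The map $\cN$ sends $X^\infty\times X^\infty$ into $X_0^\infty$, and
\[
\|\cN(V,W)\|_s\leq C_s\big(\|V\|_{s+1}\|W\|_3+\|V\|_3\|W\|_{s+1}\big).
\]
\item Let $U$ and $F$ be continuous in time with values in $X^\infty$, and let
\begin{equation}\label{eq:lin}
\partial_tW+2\cN(U,W)=F.
\end{equation}
For any time $t'$, put $w_s:=\|W(t')\|_s+|F|_s$. Then
\[
\sup_t\|W(t)\|_s\leq C(s,|U|_4)\big(w_s+|U|_{s+1}w_3\big).
\]
\item Let $V$ be of class $C^1$ with values in $X^\infty$, and suppose that it satisfies \eqref{eq:abstract} with an additional term $F$ on the right. Let $U$ solve \eqref{eq:abstract} with the same $E$ and a smooth datum at the initial time $t'$. Put $d_s:=\|U(t')-V(t')\|_s+|F|_s$. If $d_3$ is small enough in terms of $|V|_4$, then $U$ exists on the whole interval and
\[
\sup_t\|U(t)-V(t)\|_s\leq C(s,|V|_{s+1})\,d_s.
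\]
\end{enumerate}
The constants can be taken nondecreasing in the norms displayed.
\end{lmm}

\begin{proof}
If $A\times\n=0$ on $\Gamma$, then $\curl A$ is tangent to $\Gamma$ and orthogonal to $\cH$. This applies to $A=u\times B$. Moreover, $Q(v)=P\dv(v\otimes v)$ is orthogonal to $\cK$, since rigid fields have antisymmetric gradients. The estimate in (1) is the usual product estimate.

For $W=(v,b)$, put $z^\pm:=u\pm B$ and $w^\pm:=v\pm b$. Then \eqref{eq:lin} with $F=0$ reads
\begin{equation}\label{eq:els}
\partial_tw^\pm+(z^\mp\cdot\nabla)w^\pm+(w^\mp\cdot\nabla)z^\pm+\nabla\pi^\pm=0,
\end{equation}
where, with $\n$ extended smoothly to $\overline\Omega$,
\begin{equation}\label{eq:pressure}
\begin{aligned}
-\Delta\pi^\pm&=\textstyle\sum_{i,j}\big(\partial_iz_j^\mp\,\partial_jw_i^\pm+\partial_iw_j^\mp\,\partial_jz_i^\pm\big),\\
\partial_\n\pi^\pm&=w^\pm\cdot(z^\mp\cdot\nabla)\n+z^\pm\cdot(w^\mp\cdot\nabla)\n .
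\end{aligned}
\end{equation}
Thus $\|\nabla\pi^\pm\|_s\leq C_s(\|U\|_3\|W\|_s+\|U\|_s\|W\|_3)$. As $z^\pm$ are tangent and divergence-free, the commutator estimates give
\begin{align*}
|\langle\cN(U,W),W\rangle_{H^s}|&\leq C_s\big(\|U\|_4\|W\|_s+\|U\|_{s+1}\|W\|_3\big)\|W\|_s,\\
|\langle\cN(W,W),W\rangle_{H^s}|&\leq C_s\|W\|_3\|W\|_s^2 .
\end{align*}
Statements (2) and (3) follow from Gr\"onwall's inequality, applied first for $s=3$ and then for general $s$.
\end{proof}

We write $\cS_U(t,t')$ for the propagator of \eqref{eq:lin} with $F=0$. The background $U$ need not solve any equation. By Lemma~\ref{lem:basic}~(1), the propagator preserves $X_0^\infty$. From Hodge theory \cite{Schwarz} we recall that there is a linear operator $\mathsf{A}$ on the fields $b=Pb\perp\cH$ with
\[
\curl\mathsf{A}b=b,\qquad \mathsf{A}b\times\n=0\text{ on }\Gamma,\qquad\|\mathsf{A}b\|_{s+1}\leq C_s\|b\|_s .
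\]

We also use the Lie derivative of one-forms, $L_u\alpha:=(\curl\alpha)\times u+\nabla(u\cdot\alpha)$, for $u=Pu$. If $\partial_t\alpha+L_u\alpha=F$, then $w=P\alpha$ is the unique solution of $\partial_tw+P((\curl w)\times u)=PF$ with its initial datum. The supports of the datum and of $F$ are transported by the flow of $u$. If $F=0$, the condition $\alpha\times\n=0$ is preserved.

\subsection{Stresses in the control region}
Near one point of each $\omega\cap\Gamma_i$, choose coordinates $(y_1,y_2,y_3)$ as follows. The coordinate $y_3$ is the distance to $\Gamma$. The coordinates $y_1,y_2$ are constant along normal lines, vanish at the chosen point, and have orthonormal gradients there. Put
\[
\omega_i(\varrho):=\{|y_1|,|y_2|<\varrho,\ 0\leq y_3<\varrho\},\qquad\omega(\varrho):=\textstyle\bigcup_i\omega_i(\varrho),
\]
and, for $l=0,1,2$,
\[
\nu:=\nabla y_3,\qquad\phi_l:=y_1\cos(l\pi/3)+y_2\sin(l\pi/3),\qquad\xi_l:=\nabla\phi_l\times\nu .
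\]
Note that $|\nu|=1$, $(\nu\cdot\nabla)\nu=0$ and $\nabla\phi_l\cdot\nu=0$. Fix $r>0$ so small that the sets $\overline{\omega_i(5r)}$ are disjoint subsets of $\omega$ on which the following holds. The tensors $\xi_l\otimes\xi_l$ form a basis of the symmetric tensors that annihilate $\nu$, and
\begin{equation}\label{eq:gamma}
\mathrm{Id}-\nu\otimes\nu=\textstyle\sum_l\gamma_l\,\xi_l\otimes\xi_l\quad\text{with }\gamma_l\geq1/2 .
\end{equation}
This is possible because $\gamma_l=2/3$ at the chosen points. Let $\cE$ be the space of smooth fields $A$ supported in $\omega(5r)$ with $A\times\n=0$ on $\Gamma$.

A field $f$ supported in $\omega(5r)$ is called \emph{balanced} if $\int_{\omega_i(5r)}f\cdot R=0$ for every $i$ and every rigid $R$. Balanced fields are orthogonal to $\cK$. Choose balls $D_i$ with $\overline{D_i}\subseteq\omega_i(r)\cap\Omega$, and put $D:=\bigcup_iD_i$. Let $\cZ_i$ be the space of balanced fields in $C_c^\infty(D_i;\mathbb{R}^3)$, and put $\cZ:=\bigoplus_i\cZ_i$. With fixed nonzero functions $0\leq\chi_i\in C^\infty_c(D_i)$, define
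\[
\mathcal{D}:=\big\{\textstyle\sum_i\chi_iR_i\mid R_1,\dots,R_I\text{ rigid}\big\}.
\]
For $f$ supported in $\omega(5r)$, let $\cM f$ be the unique element of $\mathcal{D}$ such that $f-\cM f$ is balanced.

Finally, fix a smooth $\chi\colon\overline\Omega\to[0,1]$ that is supported in $\omega(2r)$ and equals one on $\omega(r)$. Let $\mathcal{F}$ be the space of smooth balanced fields supported in $\supp\chi$.

The next lemma is well known; compare Isett and Oh \cite{IO}.

\begin{lmm}\label{lem:antidiv}
Let $\varrho\in\{3r,5r\}$. Every balanced $f\in C_c^\infty(\omega(\varrho)\cap\Omega)$ equals $\dv\Sigma$ for a symmetric tensor $\Sigma\in C_c^\infty(\omega(\varrho)\cap\Omega)$, which depends linearly on $f$ and satisfies $\|\Sigma\|_s\leq C_s\|f\|_s$.
\end{lmm}

\begin{proof}
We work in one component and sum over repeated indices. Bogovski\u{\i}'s operator \cite[Section III.3]{Galdi} solves the divergence equation in $C_c^\infty$ for data of mean zero, with bounds in all $H^s$. It gives $T$ with $\partial_jT_{ij}=f_i$. As $f$ is orthogonal to rotations, the antisymmetric part of $T$ has mean zero. Hence it equals $\partial_kC_{ijk}$, with $C$ antisymmetric in $i,j$. Take $\Sigma_{ij}:=\frac12(T_{ij}+T_{ji})+\partial_k(C_{ikj}+C_{jki})$.
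\end{proof}

Let $\vartheta$ be a cutoff that is supported in $\omega(4r)$ and equals one near $\overline{\omega(3r)}$. Let $\bar A_1,\dots,\bar A_J\in\cE$ be a list of the fields $\vartheta\phi_l\nu$ and $\frac12\vartheta\phi_l^2\nu$, for all $l$ and all patches $\omega_i(5r)$. Put
\begin{equation}\label{eq:Bbar}
\bar B_j:=\curl\bar A_j,\qquad g:=\textstyle\sum_jQ(\bar B_j).
\end{equation}
Since $\curl\nu=0$, one has $\bar B_j\cdot\nu=0$ everywhere.

\begin{lmm}\label{lem:stress}
There are linear maps $A_j\colon\mathcal{F}\to\cE$ with $\|A_j[f]\|_s\leq C_s\|f\|_{s+1}$ such that the fields $b_j:=\curl A_j[f]$ satisfy
\begin{equation}\label{eq:stress}
\sum_{j=1}^JP\big((\bar B_j\cdot\nabla)b_j+(b_j\cdot\nabla)\bar B_j\big)=Pf .
\end{equation}
\end{lmm}

\begin{proof}
We work in one patch. Solve, along the normal lines and with zero data on $\Gamma$, the linear ordinary differential equations
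\[
(\nu\cdot\nabla)w+(w\cdot\nabla)\nu+(\dv\nu)w=f-(f\cdot\nu)\nu,\qquad\dv(\beta\nu)=f\cdot\nu-\dv w .
\]
Then $\Sigma^0:=\nu\otimes w+w\otimes\nu+\beta\,\nu\otimes\nu$ satisfies $\dv\Sigma^0=f$. It vanishes on $\Gamma$ and for $\max(|y_1|,|y_2|)\geq2r$, and its $H^s$ norm is at most $C_s\|f\|_{s+1}$. Let $\eta=\eta(y_3)$ be a cutoff equal to one on $[0,r]$ and to zero on $[2r,\infty)$. The field $f-\dv(\eta\Sigma^0)=(1-\eta)f-\Sigma^0\nabla\eta$ is balanced and compactly supported in $\omega(3r)\cap\Omega$. By Lemma~\ref{lem:antidiv}, we obtain $f=\dv\Sigma$ with a symmetric $\Sigma$ that is supported in $\omega(3r)$ and vanishes on $\Gamma$.

The tensor $S:=\Sigma-(\nu\cdot\Sigma\nu)\,\mathrm{Id}$ satisfies $P\dv S=Pf$ and $\nu\cdot S\nu=0$. It can therefore be written as
\[
S=\textstyle\sum_l(\xi_l\otimes Y_l+Y_l\otimes\xi_l),\qquad Y_l=s_l\xi_l+r_l\nu,
\]
where $r_2=0$ and the coefficients are pointwise linear in $S$. The fields $a_l:=s_l\nu-|\xi_l|^{-2}r_l\xi_l$ belong to $\cE$, and $\nabla\phi_l\times a_l=Y_l$. On $\omega(3r)$ one has $\curl(\vartheta\phi_l\nu)=\xi_l$ and $\curl(\frac12\vartheta\phi_l^2\nu)=\phi_l\xi_l$. We pair these two fields with the potentials $\phi_la_l$ and $-a_l$, respectively. The identity
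\[
\xi_l\otimes\curl(\phi_la_l)-\phi_l\xi_l\otimes\curl a_l=\xi_l\otimes Y_l
\]
then gives $\sum_j(\bar B_j\otimes b_j+b_j\otimes\bar B_j)=S$. Applying $P\dv$ yields \eqref{eq:stress}.
\end{proof}

\subsection{Potential flows}
For $a\in\cZ$, write $Pa=a-\nabla\theta_a$, where $\Delta\theta_a=\dv a$ and $\partial_\n\theta_a=0$.

\begin{lmm}\label{lem:runge}
Fix $i$. Let $\mu$ be a distribution with $\langle\mu,1\rangle=0$ and $\langle\mu,\theta_a\rangle=0$ for all $a\in\cZ_i$.
\begin{enumerate}
\item If $\mu$ is supported at a point $x\in\Omega\setminus\overline{D_i}$, then it annihilates every function that is harmonic near $x$.
\item If $\mu$ is a distribution on $\Gamma$, then $\mu=c\cdot\n$ for a constant vector $c$.
\end{enumerate}
\end{lmm}

\begin{proof}
In the first case solve $-\Delta h=\mu$, $\partial_\n h=0$. In the second case solve $\Delta h=0$, $\partial_\n h=\mu$; see \cite[Chapter 2]{LM} for distributional data. Green's formula gives $\int a\cdot\nabla h=\langle\mu,\theta_a\rangle=0$ for all $a\in\cZ_i$. Thus $\nabla h$ is rigid in $D_i$, and hence constant there. By analyticity, $h$ agrees with an affine function $h_0$ in $\Omega\setminus\{x\}$, respectively in $\Omega$. In the first case $\mu=-\Delta(h-h_0)$, where $h-h_0$ is supported at $x$. In the second case $\mu=\partial_\n h_0$.
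\end{proof}

For $a\in\cZ$, put $q(a):=-(\curl a)\times Pa$. This field is supported in $D$, and $Pq(a)=-Q(Pa)$. In particular, $q(a)\perp\cK$.

\begin{lmm}\label{lem:moments}
Every element of $\mathcal{D}\cap\cK^\perp$ is a finite sum of fields $\cM q(a)$ with $a\in\cZ$.
\end{lmm}

\begin{proof}
These sums form a convex cone in the finite-dimensional space $\mathcal{D}\cap\cK^\perp$. A proper convex cone lies in a closed half-space. It therefore suffices to show that if rigid fields $R_1,\dots,R_I$ satisfy
\begin{equation}\label{eq:halfspace}
\sum_i\int_{D_i}q(a)\cdot R_i\,dx\geq0\quad\text{for all }a\in\cZ,
\end{equation}
then $R_1=\dots=R_I\in\cK$.

Let $a\in\cZ_i$ and $v:=Pa$. Since $q(a)=\frac12\nabla|v|^2-\dv(v\otimes v)$, the left side of \eqref{eq:halfspace} equals
\begin{equation}\label{eq:form}
\frac12\int_\Gamma|\nabla_\Gamma\theta_a|^2\,R_i\cdot\n\,d\Gamma .
\end{equation}
Suppose that $R_i\notin\cK$. As $R_i\cdot\n$ has mean zero on $\Gamma$, it is negative on a small disc. The continuous quadratic form on $H^1(\Gamma)$ defined by \eqref{eq:form} is negative definite on the infinite-dimensional space of test functions on this disc. By Lemma~\ref{lem:runge}~(2), the traces of the $\theta_a$ and the constants span a space whose closure in $H^1(\Gamma)$ has codimension at most three. Hence \eqref{eq:form} is negative for some $a\in\cZ_i$, a contradiction. So all $R_i$ lie in $\cK$.

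Now let $i\neq j$ and $R:=R_i-R_j$, and take $a=a'\pm a''$ with $a'\in\cZ_i$, $a''\in\cZ_j$. Since $q(a)\perp R_j$ and $q(a')\perp R$, the left side of \eqref{eq:halfspace} equals
\[
\pm\int_{D_i}\big((\curl a')\times\nabla\theta_{a''}\big)\cdot R\,dx=\pm\int_{D_i}a'\cdot\nabla(R\cdot\nabla\theta_{a''})\,dx .
\]
This must vanish for all $a'$, so $R\cdot\nabla\theta_{a''}$ is affine in $D_i$. If $R\neq0$, choose $x\in D_i$ with $R(x)\neq0$. Choose Cartesian coordinates $z$ centred at $x$ whose first axis points along $R(x)$. The distribution $\theta\mapsto\partial_{z_1}^2(R\cdot\nabla\theta)(x)$ annihilates the constants and all $\theta_{a''}$, but not the harmonic function $z_1^3-3z_1z_2^2$. This contradicts Lemma~\ref{lem:runge}~(1).
\end{proof}

\begin{lmm}\label{lem:flush}
Every point of $\overline\Omega$ is mapped into $\omega(r)$ by a finite composition of time-one flows of fields $Pa$, $a\in\cZ$.
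\end{lmm}

\begin{proof}
These compositions form a group. Apply Lemma~\ref{lem:runge} to $\mu\colon\theta\mapsto\xi\cdot\nabla\theta(x)$, where $\xi\neq0$. It shows that the vectors $Pa(x)$, $a\in\cZ_1$, span $\mathbb{R}^3$ if $x\in\Omega\setminus\overline{D_1}$, and that they span the tangent plane if $x\in\Gamma$. By the inverse function theorem, the orbits meet $\Omega\setminus\overline{D_1}$ and $\Gamma$ in relatively open sets. Hence each of the connected sets $\Omega\setminus\overline{D_1}$, $\Gamma_1,\dots,\Gamma_I$ lies in a single orbit. Each of them meets $\omega(r)$, and $\overline{D_1}\subseteq\omega(r)$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

The main step is the following local result, whose proof occupies Section~\ref{sec:local}.

\begin{prpstn}\label{prop:local}
Let $\ell\in\mathbb{N}_0$. There are $s_*\in\mathbb{N}$ and $\varepsilon_*>0$ with the following property. If $\Uin,\Ufin\in X^\infty$ satisfy
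\[
\Ufin-\Uin\in X_0^\infty,\qquad\|\Uin\|_{s_*}+\|\Ufin\|_{s_*}\leq\varepsilon_*,
\]
then there is a control of class $C^\ell$ on $[0,1]$ such that the solution of \eqref{eq:abstract} with $U(0)=\Uin$ exists on $[0,1]$ and satisfies $U(1)=\Ufin$.
\end{prpstn}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
By Lemma~\ref{lem:basic}~(1) and its proof, $\partial_tU\in X_0^\infty$ for every controlled solution. Hence (1) implies (2).

Assume (2). If $(U,E)$ solves \eqref{eq:abstract} on $[0,1]$, then $\varepsilon^{-1}U(t/\varepsilon)$ and $\varepsilon^{-2}E(t/\varepsilon)$ solve it on $[0,\varepsilon]$. Choose $\varepsilon=T/p$ with an integer $p$ so large that Proposition~\ref{prop:local} applies to the two pairs
\[
\big(\varepsilon(u_0,B_0),\,\varepsilon(u_T,B_T)\big)\quad\text{and}\quad\big(\varepsilon(u_T,B_T),\,\varepsilon(u_T,B_T)\big).
\]
After rescaling, the first solution joins $(u_0,B_0)$ to $(u_T,B_T)$ in time $\varepsilon$. The second one leads from $(u_T,B_T)$ back to itself in time $\varepsilon$, and we append it $p-1$ times. The controls vanish near the junctions, so the result is a control of class $C^\ell$ on $[0,T]$. The time regularity of the solution follows from the equation.

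For the corollary, note that $\cH=\{0\}$ if $\Omega$ is simply connected. The flow of a nonzero $R\in\cK$ preserves the bounded set $\Omega$, so it consists of the rotations about an axis.
\end{proof}

\section{Proof of the local controllability result}\label{sec:local}

We first solve the linearized problem with impulses in both equations. Next we show which velocity jumps can be imitated by the control $E$, and we use them to build a first approximation. This approximation is then corrected by an iteration.

\subsection{The return method trajectory}
Let $a_1,\dots,a_{m-1}\in\cZ$. Put $t_k:=k/(m+1)$ for $1\leq k\leq m$, and $d:=1/(8(m+1))$. Take $0\leq\varsigma\in C_c^\infty((2d,6d))$ with integral one, and define
\begin{equation}\label{eq:ref}
\bar\alpha(t):=\sum_{k=1}^{m-1}\varsigma(t-t_k)a_k,\qquad\bar u:=P\bar\alpha,\qquad\bar U:=(\bar u,0).
\end{equation}
Thus $\bar U$ vanishes near $t=0$, near $t=1$, and on the intervals $[t_k-2d,t_k+2d]$. Let $\Phi_t$ be the flow of $\bar u$. From $t_k$ to $t_{k+1}$ it acts as the time-one flow of $Pa_k$. We call this the \emph{move} $a_k$.

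A \emph{system of impulses} is a family $\kappa=(f_k,G_k)_{1\leq k\leq m}$ with $f_k\in\mathcal{F}$ and $G_k\in\cE$. It acts on the linearized equation through the jumps
\[
W(t_k+)-W(t_k-)=(Pf_k,\curl G_k)\in X_0^\infty .
\]
For a background $U$, this gives
\[
W(1)=\cS_U(1,0)\big(W(0)+\Lambda_U\kappa\big),\qquad\Lambda_U\kappa:=\sum_k\cS_U(0,t_k)(Pf_k,\curl G_k).
\]

\begin{lmm}\label{lem:reference}
The moves can be chosen such that
\begin{enumerate}
\item the sets $\Phi_{t_k}^{-1}(\omega(r))$, $1\leq k\leq m$, cover $\overline\Omega$;
\item every element of $X_0^\infty$ equals $\Lambda_{\bar U}\kappa$ for a system of impulses $\kappa$.
\end{enumerate}
\end{lmm}

\begin{proof}
Call a move $a$ \emph{short} if the flow of $Pa$ keeps $\overline D$ inside $\omega(r)$ for all times in $[-1,1]$. Every move is a composition of short ones. By Lemma~\ref{lem:flush} and compactness, there are finitely many compositions of short moves such that each point of $\overline\Omega$ is sent into $\omega(r)$ by one of them. The first phase of $\bar u$ consists of these compositions, each followed by its inverse. This gives (1).

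By Lemma~\ref{lem:moments}, there are $\hat a_1,\dots,\hat a_p\in\cZ$ such that the fields $\cM q(\hat a_j)$ span $\mathcal{D}\cap\cK^\perp$. The second phase consists of the moves $\varepsilon\hat a_1,\dots,\varepsilon\hat a_p$, with a small $\varepsilon>0$ to be chosen. The effect of a move on the linearized equation does not depend on the time parametrization, and hence not on $m$.

For (2), we must steer any $W(0)=(v_0,b_0)\in X_0^\infty$ to zero. Write $W=(v,b)=(P\alpha,\curl A)$, where $\alpha(0)=v_0$, $A(0)=\mathsf{A}b_0$ and, between the impulses,
\begin{equation}\label{eq:gauge}
\partial_t\alpha+L_{\bar u}\alpha=-(\curl\bar\alpha)\times v,\qquad\partial_tA+L_{\bar u}A=0 .
\end{equation}
At each $t_k$ we use $f_k=-\chi\alpha+\cM(\chi\alpha)$ and $G_k=-\chi A$, that is, we replace
\begin{equation}\label{eq:clean}
\alpha\ \text{ by }\ (1-\chi)\alpha+\cM(\chi\alpha),\qquad A\ \text{ by }\ (1-\chi)A .
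\end{equation}
The source in \eqref{eq:gauge} and the elements of $\mathcal{D}$ are supported in $D$. As the moves are short, their contributions lie in $\omega(r)$ at the next impulse, where \eqref{eq:clean} replaces them by an element of $\mathcal{D}$. It follows by induction that, at time $t_k+$, both $A$ and the difference between $\alpha$ and some element of $\mathcal{D}$ vanish on $\Phi_{t_k}\Phi_{t_{k'}}^{-1}(\omega(r))$ for all $k'\leq k$. After the first phase, therefore, $A=0$ and $\alpha\in\mathcal{D}$.

In the second phase we continue to apply \eqref{eq:clean}. In addition, we add $c_j\hat a_j\in\mathcal{F}$ to $\alpha$ just before the move $\varepsilon\hat a_j$, where $c\in\mathbb{R}^p$. By \eqref{eq:gauge}, this move turns $\hat a_j$ into
\[
\hat a_j+\varepsilon\big(2q(\hat a_j)-\nabla(\hat a_j\cdot P\hat a_j)\big)+O(\varepsilon^2),
\]
which is supported in $\omega(r)$. The field $\hat a_j$ and the gradient are balanced, so \eqref{eq:clean} leaves $2\varepsilon\cM q(\hat a_j)+O(\varepsilon^2)$. Each later move, followed by \eqref{eq:clean}, acts on $\mathcal{D}$ as $\mathrm{Id}+O(\varepsilon)$. The final value of $\alpha$ is thus an affine function of $c$, with linear part
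\[
c\mapsto2\varepsilon\textstyle\sum_jc_j\,\cM q(\hat a_j)+O(\varepsilon^2|c|).
\]
Its values lie in $\mathcal{D}\cap\cK^\perp$, because $W$ stays in $X_0^\infty$. For a small $\varepsilon$, independent of $W(0)$, the linear part maps onto this space. We choose $c$ such that the final value is zero.
\end{proof}

From now on $\bar U$ is fixed as in Lemma~\ref{lem:reference}.

\subsection{The linearized problem near the return method trajectory}

\begin{prpstn}\label{prop:linear}
There is $\rho\in(0,1)$ such that the following holds for all $U\in C^0([0,1];X^\infty)$ with $|U-\bar U|_5\leq\rho$. For each $e\in X_0^\infty$ there is a system of impulses with
\begin{gather*}
\sum_k\cS_U(1,t_k)(Pf_k,\curl G_k)=e,\\
\sum_k\big(\|f_k\|_s+\|G_k\|_s\big)\leq C_s\big(\|e\|_s+|U|_{s+1}\|e\|_3\big)\quad\text{for all }s\geq3 .
\end{gather*}
The constants $C_s$ do not depend on $U$.
\end{prpstn}

\begin{proof}
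\emph{Step 1. Cutting off the state.}
Given $w\in X_0^\infty$, let $W=(v,b)$ solve the linearized equation with $W(0)=w$ and with the impulses
\[
f_k=-\chi v(t_k-)+\cM\big(\chi v(t_k-)\big),\qquad G_k=-\chi\,\mathsf{A}b(t_k-).
\]
Denote this system by $\kappa_Uw$, and put $\cR_Uw:=w+\Lambda_U\kappa_Uw=\cS_U(0,1)W(1)$. One has $P(\chi v)=\chi v-\nabla\theta$, where $\Delta\theta=\nabla\chi\cdot v$ and $\partial_\n\theta=0$. Also $\curl(\chi\mathsf{A}b)=\chi b+\nabla\chi\times\mathsf{A}b$. Consequently,
\begin{equation}\label{eq:jump}
\|W(t_k+)-(1-\chi)W(t_k-)\|_{s+1}\leq C_s\|W(t_k-)\|_s .
\end{equation}
Together with Lemma~\ref{lem:basic}~(2), this gives
\begin{equation}\label{eq:Wtame}
\sup_t\|W(t)\|_s\leq C_s\big(\|w\|_s+|U|_{s+1}\|w\|_3\big),
\end{equation}
and the same bound holds for $\kappa_Uw$.

\emph{Step 2. The remainder gains a derivative.}
We claim that, for a small $\rho$ independent of $s$,
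\begin{equation}\label{eq:gain}
\|\cR_Uw\|_{s+1}\leq C_s\big(\|w\|_s+|U|_{s+2}\|w\|_3\big),\qquad s\geq3 .
\end{equation}
By Lemma~\ref{lem:reference}~(1), there are smooth functions $\psi_k$, supported in $\Phi_{t_k}^{-1}(\omega(r))$, such that the sets $\{\psi_k>3\}$ cover $\overline\Omega$. Let $h$ be smooth and nondecreasing, with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. Fix $k$ and put
\[
\zeta(t):=h\big(\psi_k\circ\Phi_t^{-1}-\beta(t)\big),\qquad\beta(t):=C_0\int_0^t\|U-\bar U\|_3\,dt' .
\]
For a large fixed $C_0$, one has $(\partial_t+z^\pm\cdot\nabla)\zeta\leq0$ for both Els\"asser variables $z^\pm$ of $U$. We require $C_0\rho\leq1$. Then $\zeta(1)=1$ on $\Phi_1(\{\psi_k>3\})$, while $\zeta(t_k)(1-\chi)=0$. All spatial derivatives of $\zeta$ are bounded independently of $U$.

Let $y(t)^2:=\sum_\pm\sum_{|\gamma|=s+1}\|\zeta\,\partial^\gamma w^\pm\|_0^2$, with $w^\pm$ as in \eqref{eq:els}, and put
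\[
\Theta:=\|U\|_4\,y+\|U\|_4\|W\|_s+\|U\|_{s+2}\|W\|_3 .
\]
Apply $\partial^\gamma$ to \eqref{eq:els} and test with $\zeta^2\partial^\gamma w^\pm$. The transport term produces no boundary contribution, and the term containing $(\partial_t+z^\mp\cdot\nabla)\zeta$ has the good sign. The commutator $\zeta[\partial^\gamma,z^\mp\cdot\nabla]w^\pm$ and the term $\zeta\partial^\gamma((w^\mp\cdot\nabla)z^\pm)$ are bounded in $L^2$ by $C_s\Theta$. Indeed, the terms with $s+1$ derivatives on $W$ carry the factor $\zeta$, and the others are covered by the product estimate. For the pressure, normalized to mean zero, elliptic regularity for $\zeta\pi^\pm$ and \eqref{eq:pressure} give in the same way
\[
\|\zeta\,\partial^\gamma\nabla\pi^\pm\|_0\leq C_s\big(\|\zeta\Delta\pi^\pm\|_s+\|\zeta\partial_\n\pi^\pm\|_{H^{s+1/2}(\Gamma)}+\|\pi^\pm\|_{s+1}\big)\leq C_s\Theta .
\]
Hence $y'\leq C_s\Theta$ between the impulses. By \eqref{eq:jump}, one has $y(t_k+)\leq C_s\|W(t_k-)\|_s$, and each later impulse increases $y$ by at most $C_s\sup_t\|W\|_s$. Gr\"onwall's inequality and \eqref{eq:Wtame} bound $y(1)$ by the right side of \eqref{eq:gain}. Summing over $k$ gives this bound for $\|W(1)\|_{s+1}$, and Lemma~\ref{lem:basic}~(2) yields \eqref{eq:gain}.

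\emph{Step 3. Removing the remainder.}
By \eqref{eq:gain}, the operators $\cR_U$ extend to uniformly bounded maps $X_0^3\to X_0^4$. The embedding $X_0^4\subseteq X_0^3$ is compact, and $X_0^\infty$ is dense in $X^3_0$. Hence there is an $H^3$-orthogonal projection $\Pi$ onto a finite-dimensional subspace of $X_0^\infty$ such that $(1-\Pi)\cR_U$ has norm at most $1/4$ on $X_0^3$, for all $U$ under consideration. By Lemma~\ref{lem:reference}~(2), there is a linear map $\mathcal{L}$ from the range of $\Pi$ to systems of impulses with $\Lambda_{\bar U}\mathcal{L}=\mathrm{Id}$. Then
\[
\Lambda_U(-\kappa_U+\mathcal{L}\Pi\cR_U)=\mathrm{Id}-\cR_U',\qquad\cR_U':=(1-\Pi)\cR_U-(\Lambda_U-\Lambda_{\bar U})\mathcal{L}\Pi\cR_U .
\]
By Lemma~\ref{lem:basic}, the last term has norm at most $C|U-\bar U|_4$ on $X_0^3$. After reducing $\rho$, the operator $\cR_U'$ has norm at most $1/2$ on $X_0^3$. It also satisfies \eqref{eq:gain}. Therefore the equation $w=\cS_U(0,1)e+\cR_U'w$ has a solution in $X_0^3$. By induction on $s$, this solution is smooth and
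\[
\|w\|_s\leq C_s\big(\|e\|_s+|U|_{s+1}\|e\|_3\big).
\]
The impulses $(-\kappa_U+\mathcal{L}\Pi\cR_U)w$ have the required properties.
\end{proof}

\subsection{Velocity jumps produced by magnetic pulses}
Let $\cC$ be the set of smooth fields $h=Ph$ with the following property. For all $V\in X^\infty$, $s\geq3$ and $\varepsilon>0$, there are $\tau\in(0,\varepsilon)$ and a smooth control $E$, with values in $\cE$ and compact support in $(0,\tau)$, such that the solution of \eqref{eq:abstract} with $U(0)=V$ satisfies
\[
\|U(\tau)-V-(h,0)\|_s+\int_0^\tau\|U(t)\|_s\,dt<\varepsilon .
\]
It follows from the definition that $\cC$ is closed under sums and under limits in $C^\infty$.

\begin{lmm}\label{lem:cone}
The set $\cC$ contains
\begin{enumerate}
\item $Pf$, for every $f\in C_c^\infty(\omega(5r)\cap\Omega;\mathbb{R}^3)$ with $f\perp\cK$;
\item all nonnegative multiples of $-g$, where $g$ is defined in \eqref{eq:Bbar}.
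\end{enumerate}
\end{lmm}

\begin{proof}
\emph{Step 1. Magnetic pulses.}
Let $b=\curl A$ with $A\in\cE$. Take $\varphi\in C_c^\infty((0,1))$ with $\int\varphi^2=1$, and use the control $E=\partial_t(\tau^{-1/2}\varphi(t/\tau))A$. The function
\[
V+\Big(Q(b)\int_0^{t/\tau}\varphi^2,\ \tau^{-1/2}\varphi(t/\tau)\,b\Big)
\]
solves \eqref{eq:abstract} on $[0,\tau]$ up to an error of size $O(\tau^{1/2})$ in each norm $|\cdot|_s$. Its own norms $|\cdot|_s$ are $O(\tau^{1/2})$ as well. By Lemma~\ref{lem:basic}~(3), we obtain $Q(b)\in\cC$.

Now let $a\in\cE$, let $\phi$ be smooth near $\supp a$, and put $Y:=\nabla\phi\times a$. The fields $b_1:=L^{-1}\curl(a\cos L\phi)$ and $b_2:=L^{-1}\curl(a\sin L\phi)$ satisfy
\[
b_1\otimes b_1+b_2\otimes b_2=Y\otimes Y+L^{-2}\curl a\otimes\curl a .
\]
Letting $L\to\infty$, we find that
\begin{equation}\label{eq:rankone}
P\dv(Y\otimes Y)\in\cC .
\end{equation}
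This applies to $Y=\beta e$, for a constant vector $e$ and $\beta\in C_c^\infty(\omega(5r)\cap\Omega)$. It also applies to $Y=\beta\xi_l$, for any smooth $\beta$ supported in $\omega(5r)$; here one takes $a=\beta\nu$ and $\phi=\phi_l$.

\emph{Step 2. Balanced interior forces.}
We use the rank-one decomposition familiar from convex integration \cite{Nash,DS}. Let $f\in C_c^\infty(\omega(5r)\cap\Omega)$ be balanced, and write $f=\dv\Sigma$ by Lemma~\ref{lem:antidiv}. Let $e_1,\dots,e_6$ be the vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$. The tensors $e_i\otimes e_i$ form a basis of the symmetric matrices, and their sum is $4\,\mathrm{Id}$. Write $\Sigma=\sum_i\beta_i\,e_i\otimes e_i$, and take $\eta\in C_c^\infty(\omega(5r)\cap\Omega)$ equal to one on $\supp\Sigma$. For large $L$,
\[
\Sigma+4L\eta^2\,\mathrm{Id}=\textstyle\sum_i\big(\eta\sqrt{L+\beta_i}\,\big)^2e_i\otimes e_i .
\]
As $P\dv(\eta^2\,\mathrm{Id})=0$, it follows from \eqref{eq:rankone} that $Pf\in\cC$.

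\emph{Step 3. All interior forces.}
Let $h=Pa$ with $a\in\cZ$. By Step 2, all real multiples of $h$ lie in $\cC$. Starting from $V$, perform the jump $Lh$ with accuracy $1/L$, let the system evolve freely for the time $L^{-2}$, and perform the jump $-Lh$. On the middle interval, the function $V+(Lh-L^2tQ(h),0)$ solves the free equation up to an error $O(1/L)$ in $|\cdot|_s$, and its own norms $|\cdot|_s$ are $O(1/L)$. Lemma~\ref{lem:basic}~(3) shows, as $L\to\infty$, that $Pq(a)=-Q(h)\in\cC$. By Lemma~\ref{lem:moments}, every $f$ as in (1) is the sum of a balanced field and finitely many fields $q(a)$. This proves (1).

\emph{Step 4. The field $-g$.}
In each patch, take cutoffs $\eta_1(y_1,y_2)$ and $\eta_2(y_3)$ that equal one for $|y_1|,|y_2|\leq4r$ and for $y_3\leq4r$, respectively, and whose product is supported in $\omega(5r)$. Let $\varpi$ be the volume density in the coordinates $y$, and put
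\[
\beta:=\eta_1^2\eta_2^2/\varpi,\qquad S:=\beta\,(\mathrm{Id}-\nu\otimes\nu).
\]
Then $\dv S=\nabla\beta-f$, where
\[
f:=\dv(\beta\nu)\,\nu=\varpi^{-1}\eta_1^2\,(\eta_2^2)'\,\nu
\]
is supported away from $\Gamma$. Since $S$ is symmetric and $S\n=0$ on $\Gamma$, one has $f\perp\cK$. By (1), all multiples of $P\dv S=-Pf$ lie in $\cC$.

As $\bar B_j\cdot\nu=0$, we can write $\sum_j\bar B_j\otimes\bar B_j=\sum_l\beta_l\,\xi_l\otimes\xi_l$, with $\beta_l$ supported in $\omega(4r)$. By \eqref{eq:gamma}, for large $L$,
\[
LS-\sum_j\bar B_j\otimes\bar B_j=\sum_l\Big(\eta_1\eta_2\sqrt{L\gamma_l/\varpi-\beta_l}\,\Big)^2\xi_l\otimes\xi_l .
\]
By \eqref{eq:rankone}, all nonnegative multiples of $LP\dv S-g$ lie in $\cC$. This proves (2).
\end{proof}

\subsection{Construction of a first approximation}
Put $M:=\ell+2$. Let $K$ be a large even integer and $N_0$ a large number, to be chosen in this order. For $n\geq0$, define
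\begin{equation}\label{eq:parameters}
N_n:=2^nN_0,\qquad\tau_n:=N_n^{-K},\qquad\lambda_n:=\tau_n^M,\qquad\sigma:=(2M+3/2)K .
\end{equation}
We assume that $2\tau_0<d$. The intervals $I_{k,n}:=[t_k+\tau_n,t_k+2\tau_n]$ are pairwise disjoint and contained in $\mathcal{I}:=\bigcup_k[t_k,t_k+d]$. Fix $\varphi_0,\dots,\varphi_J\in C_c^\infty((1,2))$ with
\begin{equation}\label{eq:profiles}
\int\varphi_0=1,\qquad\int\varphi_i\varphi_j=\delta_{ij},\qquad\int t^l\varphi_j(t)\,dt=0
\end{equation}
for $1\leq i,j\leq J$ and $0\leq l<M$. Write $\varphi_j^{k,n}(t):=\varphi_j((t-t_k)/\tau_n)$. The \emph{train of pulses} and its control are
\[
Y:=\sum_{k,n}\sum_{j=1}^J\lambda_n\tau_n^{-1/2}\varphi_j^{k,n}\,(0,\bar B_j),\qquad E^Y:=\partial_t\sum_{k,n}\sum_{j=1}^J\lambda_n\tau_n^{-1/2}\varphi_j^{k,n}\bar A_j .
\]
On $I_{k,n}$ one has $\|\partial_t^lY\|_s\leq C_{s,l}\,\tau_n^{M-1/2-l}$. Hence $Y$ is of class $C^{M-1}$ in time, with bounds independent of $N_0$. Moreover, $E^Y$ is a control of class $C^\ell$, and $\partial_tY=(0,\curl E^Y)$.

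\begin{lmm}\label{lem:first}
For each integer $s_*\geq5$ there is a constant $C$ such that the following holds for all large $N_0$. If $\Uin\in X^\infty$ and $\|\Uin\|_{s_*}\leq\lambda_0^3$, then there is a control $E_0$ of class $C^\ell$, equal to $E^Y$ on $\mathcal{I}$, for which the solution $U_0$ with $U_0(0)=\Uin$ exists on $[0,1]$ and satisfies
\begin{equation}\label{eq:first}
|U_0-\bar U|_5\leq\rho/2,\qquad|U_0|_{s_*}+\sup_{t\in\mathcal{I}}\|U_0(t)\|_{s_*}\leq C,\qquad\|U_0(1)\|_{s_*}\leq C\lambda_0^3 .
\end{equation}
\end{lmm}

\begin{proof}
\emph{Step 1. A flushing flow with jumps.}
Divide each interval $[t_k+2d,t_{k+1}-2d]$ into short subintervals $[t',t'')$. On each of them, let $u^\flat$ be the solution of the unforced Euler equations with $u^\flat(t')=\bar u(t')$. Put $u^\flat:=0$ at all other times, and $U^\flat:=(u^\flat,0)$. For a fine partition, $U^\flat$ is well defined and $|U^\flat-\bar U|_5\leq\rho/4$.

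On $[t',t'')$ one has $u^\flat=P\alpha$, where $\partial_t\alpha+L_{u^\flat}\alpha=0$ and $\alpha(t')=\bar\alpha(t')$. For a fine partition, the support of $\alpha$ stays in $\omega(r)\cap\Omega$. Also $\alpha\perp\cK$, by conservation of angular momentum. By Lemma~\ref{lem:cone}~(1), all jumps of $u^\flat$ lie in $\cC$. The function $U^\flat$ is now fixed, independently of $N_0$.

\emph{Step 2. Adding the train.}
By \eqref{eq:profiles}, the integral of $-\cN(Y,Y)$ over $I_{k,n}$ equals $\lambda_n^2(g,0)$. We compensate for this in advance by setting
\[
Z(t):=-\Big(\sum_n\lambda_n^2\Big)(g,0)-\int_{t_k-d}^t\cN(Y,Y)\,dt'\quad\text{for }t\in[t_k-d,t_k+d],
\]
and $Z:=0$ at all other times. Then $Z=0$ on $[t_k+2\tau_0,t_k+d]$. The only jumps of $Z$ occur at the times $t_k-d$, and their velocity parts lie in $\cC$ by Lemma~\ref{lem:cone}~(2). Moreover, $\sup_t\|Z\|_s\leq C_s\lambda_0^2$ and $|Y|_s\leq C_s\lambda_0$.

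Between its jumps, $V:=U^\flat+Y+Z$ solves \eqref{eq:abstract} with the control $E^Y$, up to the error $2\cN(Y,Z)+\cN(Z,Z)$. This error is $O(\lambda_0^3)$ in each norm $|\cdot|_s$. Let $V'$ be the exact solution with the control $E^Y$, the initial datum $\Uin$, and the same jumps as $V$. Applying Lemma~\ref{lem:basic}~(3) between consecutive jumps gives $\sup_t\|V'-V\|_{s_*}\leq C\lambda_0^3$.

\emph{Step 3. Replacing the jumps.}
The jump times are finite in number and lie outside $\mathcal{I}\cup\{0,1\}$. Going forward in time, we replace each jump by a control as in the definition of $\cC$, acting on a short interval that begins at the jump time. By Lemma~\ref{lem:basic}~(3), the resulting solution $U_0$ can be made as close to $V'$ as we wish, both in $|\cdot|_{s_*}$ and uniformly in $H^{s_*}$ on $\mathcal{I}\cup\{1\}$. Since $V(1)=0$, this gives \eqref{eq:first}.
\end{proof}

\subsection{The iteration}
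Regard $\overline\Omega$ as a subset of a flat torus $\mathbb{T}$, on which we use the Sobolev norms defined by Fourier series. Let $\mathrm{Ext}$ be a linear extension operator that is bounded from $H^s(\Omega)$ to $H^s(\mathbb{T})$ for all $s\geq0$. Let $\mathsf{S}_N$ be the Fourier projection onto the frequencies $\xi$ with $1+|\xi|^2\leq N^2$. Denote by $P_0$ the restriction to $\Omega$ followed by the orthogonal projection onto $X_0^0$. It is bounded on each $H^s$.

Put $\varepsilon_*:=\lambda_0^3$, with $s_*$ as in Lemma~\ref{lem:step} below. Let $\Uin$ and $\Ufin$ be as in Proposition~\ref{prop:local}, and take $E_0$ and $U_0$ from Lemma~\ref{lem:first}. We construct controls $E_n$, the corresponding solutions $U_n$ with $U_n(0)=\Uin$, and smooth functions $e_n$ on $\mathbb{T}$ such that
\begin{equation}\label{eq:en}
P_0e_n=\Ufin-U_n(1).
\end{equation}
The right side belongs to $X_0^\infty$ by the conservation laws. We start with $e_0:=\mathrm{Ext}(\Ufin-U_0(1))$, and we write $\delta_n:=\|e_n\|_0$. The passage from $n$ to $n+1$ has three steps.

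\emph{Step 1.}
Let $U_n^\sharp$ be obtained by restricting $\mathsf{S}_{N_n}\mathrm{Ext}\,U_n$ to $\Omega$ and applying $P$ to both components. Let $(f_k,G_k)_k$ be the impulses given by Proposition~\ref{prop:linear} for the background $U_n^\sharp$ and the target $P_0\mathsf{S}_{N_n}e_n$.

\emph{Step 2.}
With the maps $A_j$ of Lemma~\ref{lem:stress}, put $E_{n+1}:=E_n+E_n'$, where
\begin{equation}\label{eq:increment}
E_n':=\sum_k\Big(\tau_n^{-1}\varphi_0^{k,n}G_k+\partial_t\sum_{j=1}^J\lambda_n^{-1}\tau_n^{-1/2}\varphi_j^{k,n}A_j[f_k]\Big).
\end{equation}
The first term imitates the magnetic impulse. The second one interacts with the $n$-th generation of the train and imitates the mechanical impulse.

\emph{Step 3.}
Put
\[
r_n:=P_0\mathsf{S}_{N_n}e_n-\big(U_{n+1}(1)-U_n(1)\big),\qquad e_{n+1}:=(1-\mathsf{S}_{N_n})e_n+\mathrm{Ext}\,r_n .
\]
Since $r_n\in X_0^\infty$, the identity \eqref{eq:en} holds for $n+1$.

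\begin{lmm}\label{lem:step}
There is an integer $c\geq3$, depending only on $M$, such that the following holds with $K:=2c+2$, $s_*:=\sigma+c+K$ and all large $N_0$. If $\delta_{n'}\leq N_{n'}^{-\sigma}$ for all $n'\leq n$, then the three steps are well defined and $U_{n+1}$ exists on $[0,1]$. Moreover, for all $s,l\geq0$,
\begin{align}
\sup_t\|\partial_t^lE_n'\|_s&\leq C_{s,l}\,\tau_n^{-M-3/2-l}N_n^{s+c}\,\delta_n,\label{eq:Ebound}\\
\|r_n\|_s&\leq C_s\,N_n^{s-1}\,\delta_n .\label{eq:rbound}
\end{align}
The constants do not depend on $n$. The threshold for $N_0$ does not depend on $n$ or on the data. For $s\leq\sigma$, the constant $C_s$ does not depend on $N_0$ or on the data.
\end{lmm}

We postpone the proof to Section~\ref{sec:step} and first finish the argument.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
As long as Lemma~\ref{lem:step} applies, \eqref{eq:rbound} gives
\[
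\|e_{n+1}\|_s\leq\|e_n\|_s+C_sN_n^{s-1}\delta_n,\qquad\delta_{n+1}\leq N_n^{-s}\|e_n\|_s+C_0N_n^{-1}\delta_n .
\]
Hence the quantities $z_n^s:=\max\{\|e_n\|_s,\,2^{-s}N_n^s\delta_n\}$ satisfy $z^s_{n+1}\leq(1+C_s/N_n)z^s_n$, with a new constant $C_s$. Since $\sum_nN_n^{-1}\leq2$, it follows that
\begin{equation}\label{eq:z}
N_{n+1}^s\,\delta_{n+1}\leq C_s\,z_0^s .
\end{equation}
By \eqref{eq:first}, one has $\|e_0\|_\sigma\leq C\lambda_0^3=CN_0^{-3MK}$. As $M\geq2$, this yields
\[
z_0^\sigma\leq CN_0^{\sigma-3MK}\leq CN_0^{-K/2}.
\]
For $s=\sigma$, the constant in \eqref{eq:z} does not depend on $N_0$. We can therefore fix $N_0$ so large that $\delta_0\leq N_0^{-\sigma}$, and that \eqref{eq:z} implies $\delta_{n+1}\leq N_{n+1}^{-\sigma}$. By induction, Lemma~\ref{lem:step} applies for every $n$.

Now \eqref{eq:z} holds for all $s$ and $n$, so $\delta_n$ decays faster than any power of $N_n$. By \eqref{eq:Ebound}, the series $\sum_nE_n'$ converges with all its derivatives in space and time. Thus $E:=E_0+\sum_nE_n'$ is a control of class $C^\ell$. By Lemma~\ref{lem:basic}~(3) and \eqref{eq:Un} below, the $U_n$ are bounded in each $C^0([0,1];X^s)$, and they form a Cauchy sequence there. Their limit $U$ solves \eqref{eq:abstract} with the control $E$ and $U(0)=\Uin$. Finally, \eqref{eq:en} and $\delta_n\to0$ give $U(1)=\Ufin$.
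\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}
We argue by induction on $n$ and abbreviate $N=N_n$, $\tau=\tau_n$, $\lambda=\lambda_n$, $\delta=\delta_n$. The hypothesis reads $\delta\leq\tau^{2M+3/2}$. For a number $a>0$, we write
\[
F\lesssim a\quad\text{if}\quad\|F\|_s\leq C_s\,aN^s\ \text{ for all }s\geq0 .
\]
For time-dependent $F$ this is meant uniformly in time, unless we add ``in $L^1_t$''.

By Lemma~\ref{lem:basic}, the relations $F\lesssim a$ and $F'\lesssim a'$ imply $\cN(F,F')\lesssim aa'N^7$. If $|U|_4$ is bounded and $U\lesssim1$ in $L^1_t$, then solving \eqref{eq:lin} also costs only a fixed power of $N$. The same is true of the maps in Lemma~\ref{lem:stress} and Proposition~\ref{prop:linear}. The number of such operations below depends only on $M$. We let $c$ denote the accumulated exponent, which may increase from line to line but does not depend on $K$. Its final value is also taken to bound the total loss of derivatives.

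The constants $C_s$ below depend on the data and on $N_0$ only through upper bounds for $|U_0|_{s'}+\sup_{\mathcal{I}}\|U_0\|_{s'}$ with $s'\leq s+c+K$. By \eqref{eq:first}, they are therefore uniform for $s\leq\sigma$.

\emph{Step 1. The background.}
For $n'<n$, the field $E'_{n'}$ is supported on time intervals of length $\tau_{n'}$. Hence \eqref{eq:Ebound} and the hypothesis give
\begin{equation}\label{eq:L1}
|\curl E_{n'}'|_s\leq C_s\,\tau_{n'}^{M+1}N_{n'}^{s+c+1}\leq C_sN_{n'}^{s-K}.
\end{equation}
Lemma~\ref{lem:basic}~(3), applied with $V=U_0$, yields for $s\geq3$
\begin{equation}\label{eq:Un}
\sup_t\|U_n-U_0\|_s\leq C_s\sum_{n'<n}|\curl E_{n'}'|_s\leq C_sN_0^{-1}N^{\max\{s-K+1,\,0\}} .
\end{equation}
In particular, $U_n\lesssim1$ in $L^1_t$, and $U_n\lesssim1$ uniformly on $\mathcal{I}$. Also $U_n^\sharp\lesssim1$ in $L^1_t$, and
\begin{equation}\label{eq:sharp}
U_n-U_n^\sharp\lesssim N^{1-K}=\tau N\quad\text{in }L^1_t .
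\end{equation}
Indeed, for $s\leq K-1$ this follows from the bound on $|U_n|_{K-1}$ and the properties of $\mathsf{S}_N$. For $s\geq K-1$ it follows from the bound on $|U_n|_s$. We conclude that
\[
|U_n^\sharp-\bar U|_5\leq\rho/2+CN_0^{-1}+CN^{6-K}\leq\rho
\]
for large $N_0$. So Proposition~\ref{prop:linear} applies. As $P_0\mathsf{S}_Ne_n\lesssim\delta$, it gives, together with Lemma~\ref{lem:stress},
\begin{equation}\label{eq:impulses}
f_k,\ G_k,\ A_j[f_k]\lesssim\delta N^c .
\end{equation}
The constants here involve $U_n$ only through a bound for $|U_n|_5$, because $U_n^\sharp$ has been smoothed. Hence they do not grow with $n$. This proves \eqref{eq:Ebound}. Consequently \eqref{eq:L1} holds for $n'=n$ as well. By Lemma~\ref{lem:basic}~(3), the solution $U_{n+1}$ exists on $[0,1]$ and obeys \eqref{eq:Un}, with $N_{n+1}=2N$ in place of $N$.

\emph{Step 2. The quadratic error.}
The difference $U':=U_{n+1}-U_n$ solves \eqref{eq:lin} with the background $\frac12(U_n+U_{n+1})$, zero initial datum, and the source $(0,\curl E_n')$. Thus $U'\lesssim\delta\tau^{-M-1/2}N^c$. Let $W$ solve the same problem with the background $U_n$. Then $U'-W$ solves \eqref{eq:lin} with the background $U_n$ and the source $-\cN(U',U')$. Hence
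\begin{equation}\label{eq:quadratic}
U'(1)-W(1)\lesssim\delta^2\tau^{-2M-1}N^c\leq\tau^{1/2}\delta N^c .
\end{equation}

\emph{Step 3. The linear response.}
Write $\cS(t):=\cS_{U_n}(1,t)$, so that $\partial_t\cS(t)=2\cS(t)\cN(U_n(t),\cdot)$. Since $U_n\lesssim1$ on $\mathcal{I}$, one has
\begin{equation}\label{eq:freeze}
\big(\cS(t)-\cS(t_k)\big)F\lesssim\tau aN^c\quad\text{for }t\in I_{k,n}\text{ and }F\lesssim a .
\end{equation}
Put $b_{j,k}:=\curl A_j[f_k]$ and $y_k:=\lambda^{-1}\tau^{-1/2}\sum_{j=1}^J\varphi_j^{k,n}\,(0,b_{j,k})$. Duhamel's formula and an integration by parts in time give
\begin{equation}\label{eq:duhamel}
W(1)=\sum_k\int_{I_{k,n}}\cS(t)\Big[\tau^{-1}\varphi_0^{k,n}\,(0,\curl G_k)-2\cN(Y,y_k)-2\cN(U_n-Y,y_k)\Big]dt .
\end{equation}
In the first two terms we replace $\cS(t)$ by $\cS(t_k)$. The factors $\lambda$ and $\lambda^{-1}$ cancel in $\cN(Y,y_k)$, so by \eqref{eq:freeze} the error is $\lesssim\tau\delta N^c$. The first term then integrates to $\cS(t_k)(0,\curl G_k)$. For the second one, the orthonormality in \eqref{eq:profiles} and Lemma~\ref{lem:stress} give
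\[
-2\int_{I_{k,n}}\cN(Y,y_k)\,dt=\Big(\sum_jP\big((\bar B_j\cdot\nabla)b_{j,k}+(b_{j,k}\cdot\nabla)\bar B_j\big),\,0\Big)=(Pf_k,0).
\]

It remains to show that the third term is small, in spite of the factor $\lambda^{-1}$. The earlier increments $E'_{n'}$ vanish on $I_{k,n}$. On this interval, therefore, $E_n=E^Y$ and
\[
\partial_t(U_n-Y)=-\cN(U_n,U_n).
\]
As $\partial_t^lY\lesssim1$ for $l\leq M-1$, repeated differentiation shows that on $I_{k,n}$
\[
\partial_t^lU_n\lesssim N^c\ \ (l\leq M-1),\qquad\partial_t^l(U_n-Y)\lesssim N^c\ \ (l\leq M).
\]
Hence $F_{j,k}(t):=\cS(t)\,\cN\big(U_n(t)-Y(t),(0,b_{j,k})\big)$ satisfies $\partial_t^MF_{j,k}\lesssim\delta N^c$ on $I_{k,n}$. Taylor's formula and the vanishing moments in \eqref{eq:profiles} yield
\[
\lambda^{-1}\tau^{-1/2}\int_{I_{k,n}}\varphi_j^{k,n}F_{j,k}\,dt\lesssim\lambda^{-1}\tau^{M+1/2}\delta N^c=\tau^{1/2}\delta N^c .
\]
Inserting these estimates into \eqref{eq:duhamel}, we obtain
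\begin{equation}\label{eq:response}
W(1)-\sum_k\cS_{U_n}(1,t_k)(Pf_k,\curl G_k)\lesssim\tau^{1/2}\delta N^c .
\end{equation}

\emph{Step 4. Conclusion.}
Let $W^\sharp(t):=\cS_{U_n^\sharp}(t,t_k)(Pf_k,\curl G_k)$. Its difference from the corresponding solution for the background $U_n$ solves \eqref{eq:lin} with that background and the source $2\cN(U_n-U_n^\sharp,W^\sharp)$. By \eqref{eq:sharp} and \eqref{eq:impulses}, this difference is $\lesssim\tau\delta N^c$. So \eqref{eq:response} remains true with $\cS_{U_n^\sharp}$ in place of $\cS_{U_n}$. The sum then equals $P_0\mathsf{S}_Ne_n$, by the choice of the impulses. Together with \eqref{eq:quadratic}, this gives
\[
r_n\lesssim\tau^{1/2}N^c\delta=N^{c-K/2}\delta=N^{-1}\delta,
\]
which is \eqref{eq:rbound}. \qed

\end{document}
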